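\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\ii{\mathrm i}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\gen{gen}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\sg{sg}
\numberwithin{equation}{section}

\begin{document}
\title{Yang-Mills connections with non-unique tangent cones at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct stationary admissible Yang-Mills connections on flat $\R^n$, $n\geq 10$, which have Euclidean energy growth and a continuum of inequivalent tangent cones at infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a stationary admissible Yang-Mills connection on $\R^n$, in the sense of Tian \cite{Tian}. Thus $A$ is a smooth Yang-Mills connection outside a closed set of locally finite $(n-4)$-dimensional measure, its curvature is locally square integrable, and its stress tensor
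\begin{equation}\label{stress}
T_{ab}=|F_A|^2\delta_{ab}-2\sum_e\langle F_{ae},F_{be}\rangle
\end{equation}
is divergence free on $\R^n$ in the sense of distributions. We say that $A$ has \emph{Euclidean energy growth} if
$$\sup_{R>0}R^{4-n}\int_{B_R}|F_A|^2<\infty .$$
A \emph{tangent cone at infinity} is a limit, modulo gauge, of the pull-backs of $A$ by dilations $z\mapsto R_jz$ with $R_j\to\infty$. Taking $R_j\to0$ gives the tangent cones at the origin. In both cases it is a basic question whether the limit depends on the sequence.

Positive answers are known in two settings. The first is that of cones with smooth link. Using the method of Simon \cite{Simon}, Yang \cite{Yang} proved uniqueness at an isolated singularity and at infinity under the bound $|F_A|\leq C|z|^{-2}$. Caniato and Parise \cite{CP} treated isolated singularities of almost minimizers by a log-epiperimetric inequality. The second setting is K\"ahler geometry. Chen and Sun \cite{CS} proved that an admissible Hermitian-Yang-Mills connection has a unique tangent cone at every point, however singular the link may be.

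The Yang-Mills equation is real analytic, so the theorem of Chen and Sun makes it natural to expect that smoothness of the link is only a technical hypothesis in general. We show that at infinity this is false. Write $\R^{10}=\R^5_x\times\R^5_y$ and
$$\Sigma=\{x=0\}\cup\{y=0\}.$$

\begin{thm}\label{main}
There are an $SO(24)$ bundle $E$ over $\R^{10}\setminus\Sigma$ and stationary admissible Yang-Mills cones $A_\theta$ on $E$, $\theta\in[0,\pi/2]$, no two of which are equivalent under gauge transformations and orthogonal maps of $\R^{10}$, with the following property. For any $0<\theta_-<\theta_+<\pi/2$ there is a stationary admissible Yang-Mills connection $A$ on $E$ such that:
\begin{itemize}
\item[(I).] $|F_A|\leq C\dist(\cdot,\Sigma)^{-2}$. In particular $A$ has Euclidean energy growth.
\item[(II).] The tangent cones of $A$ at infinity are exactly the $A_\theta$ with $\theta\in[\theta_-,\theta_+]$. The convergence is smooth away from $\Sigma$ and the curvatures converge in $L^2_{loc}(\R^{10})$, so there is no bubbling.
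\end{itemize}
\end{thm}

Pulling back by a linear projection gives examples on $\R^n$ for every $n\geq10$. Condition (I) is Yang's hypothesis with the origin replaced by two planes. To our knowledge these are the first stationary Yang-Mills connections with non-unique tangent cones. The theorem has two limitations. The connection $A$ is itself singular, and the result concerns infinity only. We do not settle uniqueness at a singular point, or uniqueness at infinity for connections smooth on all of $\R^n$.

The classical examples of non-uniqueness in other problems use a freedom which is absent here. White's harmonic maps \cite{White} have a specially designed target which is not analytic. The metrics of Colding and Naber \cite{CN} satisfy a curvature inequality in place of an equation. Hattori's Ricci-flat metrics \cite{Hattori} do not have Euclidean volume growth.

Our mechanism is as follows. The cones $A_\theta$ all have the same energy, and along $\{x=0\}$ they have two independent oscillating modes of instability $u_1,u_2$. The amplitude of each $u_i$ can remain nearly constant over many scales only if it is close to a member of a certain geometric sequence. While $u_1$ dominates, $\theta$ slowly decreases, and while $u_2$ dominates, $\theta$ slowly increases. A Borsuk-Ulam argument gives a solution which waits at smaller and smaller amplitudes, alternating between the two modes, each time for just as long as $\theta$ needs to cross $[\theta_-,\theta_+]$.

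Two ingredients have close precedents. An oscillating singular solution is typically the limit of an infinite sequence of critical points. This was found for harmonic maps by Bizo\'n and Chmaj \cite{BC}, explained through $\Z_2$-equivariant Morse theory by Corlette and Wald \cite{CW}, and has a Yang-Mills counterpart in work of Gastel \cite{Gastel}. The idea of prescribing signed waiting times by the Borsuk-Ulam theorem goes back to the $y$-map of Brunovsk\'y and Fiedler \cite{BF} for scalar parabolic equations. Their argument rests on the monotonicity of the number of zeros, which is not available for our elliptic system. Its role is taken by Propositions \ref{quant} and \ref{quiet}.

Section \ref{s2} reduces the equation to a system in two variables. Section \ref{s3} analyzes solutions near the cones $A_\theta$. Section \ref{s4} contains the topological argument and proves Theorem \ref{main}.

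\medskip
\noindent\textbf{Remark on notations}: The letter $C$ denotes a constant independent of the solution. In compactness arguments we omit the index of the sequence, use $O(\cdot)$ and $o(\cdot)$ along it, and pass to subsequences freely. The intervals $J\Subset I$ in such arguments are bounded and fixed up to translation.

\section{Preliminaries}\label{s2}

\subsection{Invariant connections}

Put $r_1=|x|$ and $r_2=|y|$. The group $SO(5)\times SO(5)$ acts on $\R^{10}\setminus\Sigma$ with orbits $S^4\times S^4$ and isotropy $SO(4)\times SO(4)$. We identify homogeneous bundles with representations of the isotropy group. Let $T_x,T_y$ be the tangent bundles of the two unit spheres. Identify $T_y$ with $\mathbb H$, on which the second $SO(4)$ acts through pairs of unit quaternions by $\xi\mapsto g_1\xi\bar g_2$. Let $V=\mathbb H$ with the action $w\mapsto g_2w\bar g_2$. It splits into $V_1=\R$ and $V_2=\operatorname{Im}\mathbb H$, of dimensions $d_1=1$ and $d_2=3$. Define
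$$E=T_y\oplus V\oplus(V\otimes T_x),$$
and let $\nabla^0$ be the connection induced by the Levi-Civita connections of the spheres.

Given functions $U=(u,v)=(u_1,u_2,v_1,v_2)$ of $(r_1,r_2)$, let $\Lambda$ act on $V_i$ by $v_i/\sqrt{d_i}$. For $e\in T_x$ and $e'\in T_y$ put
\begin{align*}
\Phi(e)&:V\to V\otimes T_x,& \Phi(e)w&=u_i\,w\otimes e\quad(w\in V_i),\\
\Psi(e')&:T_y\to V,& \Psi(e')\xi&=\Lambda(\overline{e'}\xi).
\end{align*}
We consider the connection $A_U=\nabla^0+(\Phi-\Phi^*)+(\Psi-\Psi^*)$. We use the norm $|B|^2=-\frac12\operatorname{tr}B^2$ on $\mathfrak{so}(E)$, and $|F|^2=\sum_{a<b}|F_{ab}|^2$. Write $\Delta_{k,l}$ for the Laplacian of $\R^k\times\R^l$ acting on functions of the two radii.

\begin{lem}\label{reduce}
The curvature of $A_U$ satisfies
\begin{equation}\label{F2}
\begin{split}
|F|^2={}&\sum_id_i\Big(\frac{4|\nabla u_i|^2}{r_1^2}+\frac{6(1-u_i^2)^2}{r_1^4}\Big)+\frac{16\sum_iu_i^2v_i^2}{r_1^2r_2^2}\\
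&+\frac{4|\nabla v|^2}{r_2^2}+\frac{6(1-|v|^2)^2+30}{r_2^4}.
\end{split}
\end{equation}
The connection $A_U$ is Yang-Mills if and only if, for $i=1,2$,
\begin{equation}\label{cart}
\Delta_{3,5}u_i+\frac{3(1-u_i^2)}{r_1^2}u_i=\frac{4v_i^2}{d_ir_2^2}u_i,\qquad
\Delta_{5,3}v_i+\frac{3(1-|v|^2)}{r_2^2}v_i=\frac{4u_i^2}{r_1^2}v_i .
\end{equation}
\end{lem}

\begin{proof}
Invariant tensors on $S^4\times S^4$ are parallel. So the curvature consists of the curvature of $\nabla^0$, commutators, and radial derivatives. The radial derivatives give the gradient terms in \eqref{F2}. We compute the other components on the unit spheres.

Each of the six pairs $e_a,e_b$ from an orthonormal basis of $T_x$ gives $(1-u_i^2)\,e_a\wedge e_b$ on $V_i\otimes T_x$. Each of the sixteen mixed pairs gives $\Phi(e)\Psi(e')-(\Phi(e)\Psi(e'))^*$, of squared norm $\sum u_i^2v_i^2$.

For the six pairs in $T_y$ it suffices by symmetry to consider $(1,\mathbf i)$. Let $L,R$ be left and right multiplication by $\mathbf i$, and put $X=v_1^2$, $Y=v_2^2/3$. The curvature of $\nabla^0$ is $-\frac12(L+R)$ on $T_y$ and $\frac12(L-R)$ on $V$. Adding the commutator gives
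\begin{equation}\label{Fy}
\begin{split}
F|_{T_y}&=-\tfrac12(1-X-3Y)L-\tfrac12(1-X+Y)R,\\
F|_V&=\tfrac12(L-R)-2\Lambda L\Lambda .
\end{split}
\end{equation}
The sum of their squared norms is
$$\tfrac12(1-X-3Y)^2+\tfrac12(1-X+Y)^2+(1-2Y)^2+4XY=1+(1-|v|^2)^2 ,$$
and $V\otimes T_x$ contributes a further $4$. This proves \eqref{F2}.

The five irreducible summands of $E$ are pairwise non-isomorphic and of real type, so $\mathfrak{so}(E)$ has no invariant vector. The action of $-1$ in each $SO(4)$ shows that a copy of $T_x$ in $\mathfrak{so}(E)$ lies in $V\otimes V\otimes T_x$, and a copy of $T_y$ lies in $T_y\otimes V$. Each occurs there exactly twice. Hence every invariant $\mathfrak{so}(E)$-valued $1$-form comes from a variation of $U$. Since $d_A^*F_A$ is invariant, it vanishes exactly when $U$ is critical for $\int|F|^2r_1^4r_2^4\,dr_1dr_2$. The Euler-Lagrange equations are \eqref{cart}.
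\end{proof}

The constants $U_\theta=(0,0,\cos\theta,\sin\theta)$ solve \eqref{cart}. We set $A_\theta=A_{U_\theta}$.

\begin{lem}\label{distinct}
No two of the $A_\theta$, $\theta\in[0,\pi/2]$, are equivalent under gauge transformations and orthogonal maps.
\end{lem}

\begin{proof}
We have $|F|^2=24r_1^{-4}+30r_2^{-4}$, so an orthogonal map relating two of these cones preserves $r_1$ and $r_2$. The endomorphism $-\sum_{a<b}F_{ab}^2$ is scalar on each irreducible summand, and is at least $3r_1^{-4}$ on $V\otimes T_x$. By \eqref{Fy}, at a point with $r_1\ll r_2=1$ its eight smallest eigenvalues are
$$24Y^2,\qquad 24Y-72Y^2,\qquad 4-8Y-8Y^2,$$
with multiplicities $4,1,3$, where $Y=\frac13\sin^2\theta$. The last two agree only for $Y=\frac14$, and then all three agree. So $24Y^2$ is the only one of multiplicity at least four, and it determines $\theta$.
\end{proof}

\subsection{The equation on the strip}

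Put $s=\sin\phi$, $c=\cos\phi$, $\varrho=sc$, and $(r_1,r_2)=e^t(s,c)$ with $0<\phi<\pi/2$. A dot denotes $\partial_t$. Let
$$d\mu=s^2c^4d\phi,\qquad d\nu=s^4c^2d\phi,$$
and let $L_\mu=(s^2c^4)^{-1}\partial_\phi s^2c^4\partial_\phi$ and $L_\nu=(s^4c^2)^{-1}\partial_\phi s^4c^2\partial_\phi$. With $m_i=4v_i^2/d_i$, the system \eqref{cart} becomes
\begin{align}
\ddot u_i+6\dot u_i+L_\mu u_i+3s^{-2}(1-u_i^2)u_i&=m_ic^{-2}u_i,\label{equ}\\
\ddot v_i+6\dot v_i+L_\nu v_i+3c^{-2}(1-|v|^2)v_i&=4s^{-2}u_i^2v_i.\label{eqv}
\end{align}
In the variable $\sigma=\log\tan\phi$, for $\sigma\leq1$, the equation for a single component $u=u_i$ reads
\begin{equation}\label{eqs}
u_{\sigma\sigma}+u_\sigma+3u(1-u^2)+\varrho^2(\ddot u+6\dot u)=O(e^{2\sigma})(|u|+|u_\sigma|).
\end{equation}
In this range $\varrho=e^\sigma(1+O(e^{2\sigma}))$, and $d\mu$ is comparable to $e^{3\sigma}d\sigma$.

\begin{defi}
A \emph{solution} on an interval $I$ is a smooth solution of \eqref{equ}, \eqref{eqv} on $I\times(0,\pi/2)$ with $|u_1|,|u_2|,|v|\leq1$.
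\end{defi}

No condition is imposed at $\phi=0$ or $\pi/2$. Interior estimates on discs of radius comparable to $\varrho$ give, away from the ends of $I$,
\begin{equation}\label{grad}
|\nabla^kU|\leq C_k\varrho^{-k}.
\end{equation}
In particular the solutions on an open interval form a compact set in $C^\infty_{loc}$.

\begin{lem}\label{flux}
For a solution on $I$ and $J\Subset I$,
$$\int_J\int_0^{\pi/4}\varrho|\nabla u_i|^2d\phi\,dt+\int_J\int_{\pi/4}^{\pi/2}\varrho|\nabla v|^2d\phi\,dt<\infty .$$
\end{lem}

\begin{proof}
Multiply \eqref{eqs} by $\chi(t)u_\sigma$, where $\chi\geq 0$ is a cutoff function, and integrate in $t$. By \eqref{grad},
$$\frac d{d\sigma}\int\chi\big(\tfrac12u_\sigma^2-\tfrac12\varrho^2\dot u^2-\tfrac34(1-u^2)^2\big)dt=-\int\chi(u_\sigma^2+\varrho^2\dot u^2)\,dt+O(e^\sigma).$$
The integral on the left is bounded. Integrating over $\sigma<0$ proves the assertion for $u_i$. The same argument applies to $v$, with $\sigma$ replaced by $-\sigma$.
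\end{proof}

\begin{prop}\label{stationary}
If $U$ is a solution on $\R$, then $A_U$ is a stationary admissible Yang-Mills connection, and $|F|\leq C\dist(\cdot,\Sigma)^{-2}$.
\end{prop}

\begin{proof}
The bound follows from \eqref{F2} and \eqref{grad}. It gives $F\in L^2_{loc}$ because $\Sigma$ has codimension five. The tensor \eqref{stress} is invariant, and is divergence free off $\Sigma$. By averaging it suffices to test it against smooth invariant vector fields. These have the form $a_1\partial_{r_1}+a_2\partial_{r_2}$ with $a_i=O(r_i)$.

Cutting off at distance $\epsilon$ from the origin gives an error $O(\epsilon^5)$, so we may assume the field vanishes near the origin. Cutting off at distance $\epsilon$ from $\{x=0\}$ then gives an error at most
$$\frac C\epsilon\int_{\epsilon<r_1<2\epsilon}\big(r_1|T_{r_1r_1}|+|T_{r_1r_2}|\big)r_1^4\,dr_1dr_2\leq C\epsilon+C\int_{\epsilon<r_1<2\epsilon}r_1|\nabla u|^2dr_1dr_2 ,$$
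where $r_2$ ranges over a compact subset of $(0,\infty)$. This tends to zero by Lemma \ref{flux}. The plane $\{y=0\}$ is treated in the same way.
\end{proof}

We write $\|\cdot\|$ for the norm of $L^2(\mu)$ on $u_i$ and of $L^2(\nu)$ on $v$, and set $\|U\|^2=\sum d_i\|u_i\|^2+\|v\|^2$. Define the following functions of $t$:
\begin{align*}
D_i&=\int\Big(\tfrac12\dot u_i^2-\tfrac12(\partial_\phi u_i)^2+\frac3{4s^2}(2u_i^2-u_i^4)-\frac{m_i}{2c^2}u_i^2\Big)d\mu,\\
W&=\int\Big(\tfrac12|v_\phi|^2+\frac3{4c^2}(1-|v|^2)^2\Big)d\nu,\\
D&=d_1D_1+d_2D_2+\tfrac12\|\dot v\|^2-W,\\
N&=\min_{\theta\in\R}\|U(t)-U_\theta\|.
\end{align*}
The integrands are bounded by \eqref{grad}, so these quantities are bounded and continuous in $(U,t)$. One may think of $D$ as the deficit of the energy density at radius $e^t$ relative to the cones $A_\theta$.

Multiply the equations by $\dot u_i$ and $\dot v_i$ and integrate. By \eqref{grad} and Lemma \ref{flux} there are no contributions from $\phi=0,\pi/2$. We obtain
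\begin{align}
\dot D_i&=-6\|\dot u_i\|^2-\frac4{d_i}\int u_i^2v_i\dot v_i\,\varrho^2d\phi,\label{monoi}\\
\dot D&=-6\|\dot U\|^2.\label{mono}
\end{align}

\section{Solutions near the circle of cones}\label{s3}

In Section \ref{s31} we introduce two model equations. In Section \ref{s32} we match them and show that a slowly varying $u_i$ has quantized amplitude. In Section \ref{s33} we show that $D$ controls the distance to the cones. In Section \ref{s34} we describe the motion of $\theta$ and the times at which $D$ varies slowly.

\subsection{Two model equations}\label{s31}

Put $\beta=\sqrt{11}/2$ and $q=e^{-\pi/\beta}$. The solutions of $w''+w'+3w=0$ are combinations of $e^{(-1/2\pm\ii\beta)\sigma}$. Their amplitude and phase are recorded by
$$a[w]=e^{(1/2-\ii\beta)\sigma}\big(w_\sigma+(\tfrac12+\ii\beta)w\big).$$
For any real function $w$,
\begin{equation}\label{aid}
\begin{split}
\partial_\sigma a[w]&=e^{(1/2-\ii\beta)\sigma}(w_{\sigma\sigma}+w_\sigma+3w),\\
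|a[w]|^2&=e^\sigma(w_\sigma^2+ww_\sigma+3w^2).
\end{split}
\end{equation}

The \emph{outer} equation is $L_\mu\psi+3s^{-2}\psi=mc^{-2}\psi$, with a constant $m\in[0,4]$. At $\phi=\pi/2$ one indicial root is nonnegative and the other is at most $-3$. So the solutions bounded there form a line, which depends continuously on $m$. For $\sigma\leq0$ we have $|\partial_\sigma a[\psi]|\leq Ce^{2\sigma}|a[\psi]|$. We may therefore choose a generator $\psi_m$ of this line and a real number $\gamma(m)$, both continuous in $m$, with
$$\lim_{\sigma\to-\infty}a[\psi_m]=e^{\ii\gamma(m)}.$$
We have $|\psi_m|\leq Cs^{-1/2}$, so $m\mapsto\psi_m$ is continuous in $L^2(\mu)$.

The \emph{inner} equation is
\begin{equation}\label{inner}
w''+w'+3w(1-w^2)=0,\qquad |w|\leq1\ \text{ on }\R .
\end{equation}
The function $\frac12w'^2-\frac34(1-w^2)^2$ decreases along its orbits. The equilibria $\pm1$ are saddles and $0$ is a stable focus. Hence the solutions are $0$, $\pm1$ and $\pm H(\cdot-\sigma_0)$, where $H$ is the separatrix from $1$ to $0$. Since $|a[H]'|\leq CH^2|a[H]|$ and $H$ decays exponentially, $a[H]$ has a limit $a_H\neq0$ at $+\infty$. For solutions other than $\pm1$, the limit of $a[w]$ thus lies on the double spiral
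$$\mathcal S=\{0\}\cup\{\pm a_He^{(1/2-\ii\beta)\sigma_0}:\sigma_0\in\R\}.$$

For $d>0$ we define the \emph{level}
$$\ell(d,m)=-\frac1\pi\Big(\beta\log\frac{2d}{|a_H|^2}+\gamma(m)-\arg a_H\Big),$$
and we set $\ell(d,m)=+\infty$ for $d\leq0$. For $d>0$ the number $q^{\ell(d,m)}$ is uniformly comparable to $d$.

\subsection{Quantization of the amplitude}\label{s32}

In this subsection $u$ stands for one component $u_i$ of a solution on $I$. For a cutoff function $0\leq\chi\in C_c^\infty(I)$ we use the Pohozaev quantity
$$P(\sigma)=\int\chi\Big(\tfrac12|a[u]|^2-\tfrac34e^\sigma u^4-\tfrac12e^\sigma\varrho^2\dot u^2\Big)dt .$$
By \eqref{grad}, $P(-\infty)=0$. Multiply \eqref{eqs} by $\chi e^\sigma(u_\sigma+\frac12u)$ and integrate by parts in $t$. This gives, for $\sigma\leq1$,
\begin{equation}\label{poh}
P'(\sigma)=\frac34e^\sigma\int\chi u^4dt+O\Big(e^{3\sigma}\int_{\supp\chi}(u^2+u_\sigma^2+\dot u^2)\,dt\Big).
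\end{equation}

\begin{lem}\label{bounds}
Suppose $\int_I(\|u\|^2+\|\dot u\|^2)\,dt\leq\delta$, and let $J\Subset I$. Then:
\begin{enumerate}
\item[(1).] $|u|\leq C\sqrt\delta$ for $t\in J$ and $\sigma\geq0$;
\item[(2).] $e^\sigma\int_J(u^2+u_\sigma^2)\,dt\leq C\delta$ for $\sigma\leq0$;
\item[(3).] $\int_{-\infty}^0\int_Je^\sigma u^4\,dt\,d\sigma\leq C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
As a function on $\R^3\times\R^5$, $|u|$ is bounded and satisfies $\Delta|u|\geq-3r_1^{-2}|u|$. This inequality extends across the codimension five set $\{r_2=0\}$. The mean value inequality gives (1).

Regard \eqref{equ} as a linear equation for $u$, apply interior estimates on discs of radius comparable to $\varrho$, and integrate in $t$. For $J\Subset J'\Subset I$ and $\sigma\leq1$ we get
\begin{equation}\label{whitney}
\int_J(u^2+u_\sigma^2)(t,\sigma)\,dt\leq C\int_{\sigma-1}^{\sigma+1}\int_{J'}u^2 .
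\end{equation}
Hence the error in \eqref{poh} has integral $O(\delta)$ over $\sigma\leq1$. Take $\chi=1$ on $J'$. Since $|P|\leq C\delta$ at some point of $[0,1]$, we obtain
$$P(\sigma)+\frac34\int_\sigma^0\int\chi e^{\sigma'}u^4\,dt\,d\sigma'\leq C\delta\qquad(\sigma\leq0).$$
Letting $\sigma\to-\infty$ gives (3). Because $|u|\leq1$,
$$P(\sigma)\geq\frac14e^\sigma\int\chi(u^2+u_\sigma^2)\,dt-\frac12e^{3\sigma}\int\chi\dot u^2dt .$$
Averaging over unit intervals in $\sigma$ and using (1) and \eqref{whitney} gives (2).
\end{proof}

\begin{prop}\label{quant}
Consider a sequence of solutions on $I$ and positive numbers $\delta\to0$ with
$$\int_I\|u\|^2dt=O(\delta),\qquad\int_I\|\dot u\|^2dt=o(\delta).$$
Suppose $m_i$ converges locally uniformly to a constant $m$. After passing to a subsequence, there is $\alpha\in\R$ such that:
\begin{enumerate}
\item[(1).] $\delta^{-1/2}u(t)\to\alpha\psi_m$ in $L^2(\mu)$, uniformly in $t\in I$;
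\item[(2).] $\delta^{-1}\int\chi D_i\,dt\to\frac12\alpha^2$ whenever $0\leq\chi\in C_c^\infty(I)$ and $\int\chi=1$;
\item[(3).] if $\alpha\neq0$, then $\dist\big(\ell(\frac12\alpha^2\delta,m),\Z\big)\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
By interior estimates $\delta^{-1/2}u$ converges in $C^1_{loc}$. The limit is independent of $t$, solves the outer equation, and is bounded near $\pi/2$. So it equals $\alpha\psi_m$ for some $\alpha$. By Lemma \ref{bounds} the convergence holds in $L^2(dt\,d\mu)$ over each $J\Subset I$. The hypothesis on $\dot u$ then gives (1).

Fix $\chi$ as in (2) and a large number $R$. We write $\epsilon_R$ for any quantity such that the upper limit of $|\epsilon_R|$ along the sequence tends to zero as $R\to\infty$. By \eqref{poh} and Lemma \ref{bounds}(2),
\begin{equation}\label{poh2}
P(\sigma)=\frac34\int_{-\infty}^\sigma\int\chi e^{\sigma'}u^4\,dt\,d\sigma'+O(\delta e^{2\sigma})+o(\delta)
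\end{equation}
uniformly for $\sigma\leq0$. Local convergence gives $P(-R)=\delta(\frac12\alpha^2+\epsilon_R)$. On the other hand, multiplying \eqref{equ} by $\chi u$ gives
$$\int\chi D_i\,dt=\frac34\iint\chi\,c^6e^\sigma u^4\,dt\,d\sigma+\int\Big(\chi\|\dot u\|^2+\tfrac12(\dot\chi-6\chi)\langle u,\dot u\rangle\Big)dt .$$
The last integral is $o(\delta)$. The region $\sigma\geq-R$ contributes $O(\delta^2)$ to the quartic term, and $c^6=1+O(e^{-2R})$ elsewhere. Comparison with \eqref{poh2} proves (2).

For (3) we first carry $a=a[u]$ across the long interval between the outer and the inner scale. By Lemma \ref{bounds}(3) there is $\sigma_1=\log\delta+R_1$, with $R_1\in[R,2R]$, at which
$$\int\chi(e^{\sigma_1}u^4+e^{3\sigma_1}\dot u^2)\,dt\leq C\delta/R .$$
By \eqref{poh2} we have $P(\sigma_1)\leq P(-R)+\delta\epsilon_R$. Therefore
\begin{equation}\label{second}
\int\chi|a(t,\sigma_1)|^2dt\leq\delta(\alpha^2+\epsilon_R).
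\end{equation}
Next combine \eqref{aid} with \eqref{eqs} and move all $t$-derivatives onto $\chi$. Using $|u|^3\leq u^2$ and Lemma \ref{bounds}(2), we find
$$\Big|\frac d{d\sigma}\int\chi a\,dt\Big|\leq C\delta e^{-\sigma/2}+C\sqrt\delta\,e^{2\sigma}.$$
Integration over $[\sigma_1,-R]$ gives $\int\chi a(t,\sigma_1)\,dt=\sqrt\delta(\alpha e^{\ii\gamma(m)}+\epsilon_R)$. Together with \eqref{second} this yields
\begin{equation}\label{variance}
\int\chi\big|\delta^{-1/2}a(t,\sigma_1)-\alpha e^{\ii\gamma(m)}\big|^2dt\leq\epsilon_R .
\end{equation}

Now we pass to the inner scale. We may assume that $\delta^{\ii\beta}\alpha e^{\ii\gamma(m)}$ converges to a number $z$. For $t\in\supp\chi$ put
$$w^t(\tau,\sigma)=u(t+\delta\tau,\sigma+\log\delta),\qquad g(t)=\int_{-1}^1\int_{-\infty}^{-\log\delta}e^{3\sigma}(w^t_\tau)^2d\sigma\,d\tau .$$
By Fubini's theorem $\int\chi g\,dt\leq C\delta^{-1}\int_I\|\dot u\|^2dt=o(1)$. Choose $t$ at which both $g$ and the squared difference in \eqref{variance} are at most three times their $\chi$-averages.

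For fixed $R$, pass to a subsequence along which $R_1$ converges and, by \eqref{grad}, $w^t$ converges locally smoothly. On $|\tau|<1$ the limit $w$ is independent of $\tau$, so it solves \eqref{inner}. Since $a(t,\sigma_1)=\delta^{1/2-\ii\beta}a[w^t](0,R_1)$, we have $|a[w](R_1)-z|\leq\epsilon_R$.

By \eqref{aid}, $|a[w]'|\leq Ce^{-\sigma}|a[w]|^3$. So for large $R$ the function $a[w]$ varies by $O(e^{-R})$ on $[R_1,\infty)$. This excludes $w\equiv\pm1$ and shows $\dist(z,\mathcal S)\leq\epsilon_R$. Hence $z\in\mathcal S$. A nonzero $z$ lies in $\mathcal S$ exactly when
$$\arg z-\arg a_H+\beta\log(|z|^2/|a_H|^2)\in\pi\Z ,$$
and this is (3).
\end{proof}

\subsection{The distance to the cones}\label{s33}

\begin{lem}\label{vlem}
Consider a sequence of solutions on $I$ and positive numbers $\delta\to0$ with $\sup_IN^2+\int_I\|\dot U\|^2dt=O(\delta)$. Then a subsequence of $v$ converges locally smoothly to a constant unit vector. For $J\Subset I$ we have:
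\begin{enumerate}
\item[(1).] $D_i(t'')-D_i(t')=-6\int_{t'}^{t''}\|\dot u_i\|^2dt+o(\delta)$, uniformly for $t',t''\in J$;
\item[(2).] if $\int_I\|\dot v\|^2dt=o(\delta)$, then $\int_JW\,dt=o(\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
There are constant unit vectors $e$, which we may assume converge, with $\|v-e\|=O(\sqrt\delta)$ on $I$. By interior estimates $\delta^{-1/2}(v-e)$ converges in $C^\infty_{loc}$ to some $\xi$. Lemma \ref{bounds} gives $\int_Ju_i^2dt\leq C\delta/s$, and \eqref{grad} gives $|\nabla v|\leq C/\varrho$. Dominated convergence in $\phi$ therefore shows
\begin{equation}\label{coupling}
\int_J\int u_i^2|\nabla v|\varrho^2d\phi\,dt=o(\delta).
\end{equation}
Now (1) follows from \eqref{monoi}.

In (2), the limit $\xi\in L^2(\nu)$ is independent of $t$ and satisfies $L_\nu\xi=6c^{-2}(\xi\cdot e)e$. The component orthogonal to $e$ has $s^4c^2\xi_\phi$ constant. Square integrability at $\phi=0$ forces this constant to vanish. For the component along $e$ the indicial roots are $0,-3$ at $\phi=0$ and $2,-3$ at $\phi=\pi/2$. The roots $-3$ are excluded by square integrability, and integration by parts shows that this component is zero. Thus the integrand of $W$ is $o(\delta)$ on compact subsets of the open strip.

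To control the ends, let $X(\phi)$ be smooth, equal to $\phi$ near $0$ and to $\phi-\pi/2$ near $\pi/2$. Put $\omega=s^4c^2$ and multiply \eqref{eqv} by $\chi(t)^2X\omega\,\partial_\phi v_i$. The boundary terms vanish by \eqref{grad}. Using \eqref{coupling} we get
\begin{multline*}
\iint\chi^2\Big(\tfrac12(X\omega'-X'\omega)|v_\phi|^2+\tfrac34(s^4X)'(1-|v|^2)^2\Big)d\phi\,dt\\
\leq C\int_I\big(\|\dot v\|^2+\chi\|\dot v\|\|v_\phi\|\big)dt+o(\delta).
\end{multline*}
Near both ends, $X\omega'-X'\omega\geq\frac12\omega$ and $(s^4X)'\geq\frac12s^4$. So the left side is at least $\frac12\int\chi^2W\,dt-o(\delta)$. Absorbing $\|v_\phi\|$ proves (2).
\end{proof}

\begin{prop}\label{coercive}
There are $\epsilon_0,C>0$ such that every solution on $[t-1,t+1]$ with $D\geq0$ and $N(t)\leq\epsilon_0$ satisfies $N(t)^2\leq CD(t-1)$.
\end{prop}

\begin{proof}
Otherwise there is a sequence with $\delta=N(t)^2\to0$ and $D(t-1)=o(\delta)$. By \eqref{mono}, $\int_{t-1}^{t+1}\|\dot U\|^2=o(\delta)$. So Lemma \ref{vlem} applies, and Proposition \ref{quant} applies to both $u_i$, with limits $\alpha_i$. They give
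$$0=\lim\delta^{-1}\int\chi D\,dt=\tfrac12\sum_id_i\alpha_i^2 .$$
Hence $\|u_i(t)\|^2=o(\delta)$. The measure $\nu$ comes from the round $S^7$. By the Poincar\'e inequality, the squared distance from $v$ to the constant unit vectors is at most $CW$. This is $o(\delta)$ at some time by Lemma \ref{vlem}(2), and hence also at time $t$. So $N(t)^2=o(\delta)$, a contradiction.
\end{proof}

\subsection{Drift and quiet times}\label{s34}

Fix a constant $C_0$. Its value will come from Proposition \ref{dirichlet}, whose proof does not use this subsection. We call a solution \emph{trapped} if
$$D>0\quad\text{and}\quad N^2\leq C_0D$$
at all times. Let $\nu_0$ be the total mass of $\nu$, and let $\bar v(t)$ be the $\nu$-average of $v$. When $D(t)$ is small, $\bar v(t)$ is close to the unit circle, and we denote its argument by $\theta(t)$. Then $|\dot\theta|\leq C\|\dot v\|$. Define the \emph{force}
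$$f(t)=\frac2{3\nu_0}\int(u_2^2-u_1^2)v_1v_2\,\varrho^2d\phi .$$

\begin{lem}\label{drift}
Suppose $U$ is trapped and $D\leq\delta$ on $[t'-2,t''+2]$, where $t'\leq t''$ and $\delta$ is small. Then $|f|\leq C\delta$ on $[t',t'']$, and
$$\Big|\theta(t'')-\theta(t')-\int_{t'}^{t''}f\,dt\Big|\leq C\sqrt\delta+C\delta\sqrt{t''-t'} .$$
\end{lem}

\begin{proof}
The bound $|f|\leq C\delta$ holds on $[t'-1,t'']$ by $N^2\leq C_0\delta$ and Lemma \ref{bounds}(1). Put $M=\nu_0^{-1}\int(v_1\dot v_2-v_2\dot v_1)\,d\nu$. Equation \eqref{eqv} gives
$$\dot M+6M=6f .$$
We have $|M|\leq C\|\dot v\|$, and $\int\|\dot v\|^2dt\leq\delta$ by \eqref{mono}. So each unit interval contains a point where $|M|\leq C\sqrt\delta$. The differential equation extends this bound to all of $[t',t'']$. Finally $\|v-\bar v\|+|1-|\bar v||\leq CN$, so $\dot\theta=M+O(\sqrt\delta\|\dot v\|)$. Integrate and use the Cauchy-Schwarz inequality.
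\end{proof}

Put $\bar m_i=4\bar v_i^2/d_i$. The level and the sign of $u_i$ are
$$\ell_i(t)=\ell(D_i(t),\bar m_i(t)),\qquad \sg_i(t)=\operatorname{sign}\langle u_i(t),\psi_{\bar m_i(t)}\rangle .$$
We write $\ell_*=\min(\ell_1,\ell_2)$ and $i'=3-i$. A time $t$ is called \emph{$\eta$-quiet} if the solution is defined on $[t-2,t+2]$ and
$$D(t-2)\leq\eta,\qquad D(t-2)\leq(1+\eta)D(t+2).$$

\begin{prop}\label{quiet}
Let $\Theta\subset(0,\pi/2)$ be a compact interval. There are an integer $p\geq1$ and constants $C,\kappa,\eta>0$ such that the following hold at the $\eta$-quiet times of any trapped solution.
\begin{enumerate}
\item[(1).] $C^{-1}q^{\ell_*(t)}\leq D(t)\leq Cq^{\ell_*(t)}$.
\item[(2).] If $\ell_i(t)\leq\ell_*(t)+p+1$, then $\dist(\ell_i(t),\Z)<\frac14$ and $\sg_i(t)\neq0$.
\item[(3).] If $\ell_{i'}(t)\geq\ell_i(t)+p-1$ and $\theta(t)\in\Theta$, then $(-1)^if(t)\geq\kappa D(t)$.
\item[(4).] Suppose two quiet times $t_1<t_2$ satisfy the hypothesis of (2) for the same $i$, and $\ell_i(t_1),\ell_i(t_2)$ have the same nearest integer $k$. Then $\sg_i(t_1)=\sg_i(t_2)$.
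\end{enumerate}
\end{prop}

\begin{proof}
Take any sequence of trapped solutions and $\eta$-quiet times $t$ with $\eta\to0$, and put $\delta=D(t)$. On $I=(t-2,t+2)$ we have $N^2=O(\delta)$ and $\int\|\dot U\|^2=o(\delta)$. We may assume that $\theta(t)$ and $\bar m_i(t)$ converge to $\theta$ and $\bar m_i$. Proposition \ref{quant} and Lemma \ref{vlem} give, uniformly on $[t-1,t+1]$,
\begin{equation}\label{qlim}
\delta^{-1/2}u_i\to\alpha_i\psi_{\bar m_i},\qquad\delta^{-1}D_i\to\tfrac12\alpha_i^2,\qquad\tfrac12\sum_id_i\alpha_i^2=1 .
\end{equation}
This proves (1) for small $\eta$. With Lemma \ref{bounds}(1) it also gives
$$\delta^{-1}f(t)\to\frac{\sin2\theta}{3\nu_0}\int\big(\alpha_2^2\psi_{\bar m_2}^2-\alpha_1^2\psi_{\bar m_1}^2\big)\varrho^2d\phi .$$
The integrals $\int\psi_m^2\varrho^2d\phi$ are bounded above and below by positive constants. Under the hypothesis of (3) we have $\alpha_{i'}^2\leq Cq^p\alpha_i^2$. So (3) holds if we fix $p$ large and then take $\kappa,\eta$ small. Under the hypothesis of (2) we have $\alpha_i\neq0$. Proposition \ref{quant}(3) then gives $\dist(\ell_i(t),\Z)\to0$, and (2) follows.

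Suppose (4) fails along a sequence with $\eta\to0$. By \eqref{qlim} we may assume $t_2-t_1\geq1$. Put $\delta=q^k$. By what we have proved, $\delta\to0$, $D(t_1-2)=O(\delta)$, and both $\ell_i(t_1)$ and $\ell_i(t_2)$ equal $k+o(1)$. Since $D$ is nonincreasing, Lemma \ref{vlem} applies around every $t\in[t_1,t_2]$, and $\bar m_i$ varies by $o(1)$ on $[t,t+1]$.

Fix $0<\epsilon<\frac12$, and let $h$ be either $k-\epsilon$ or $k+\epsilon$. We claim that, far enough along the sequence and for all $t\in[t_1,t_2]$,
\begin{equation}\label{barrier}
\ell_i(t)\geq h\quad\Longrightarrow\quad\ell_i\geq h-o(1)\text{ on }[t,t+1]\ \text{ and }\ \ell_i(t+1)\geq h .
\end{equation}
The first conclusion follows from Lemma \ref{vlem}(1). If the second fails, then $\ell_i(t)\geq h>\ell_i(t+1)$, and hence $D_i(t+1)\geq D_i(t)-o(\delta)$. Lemma \ref{vlem}(1) now gives $\int_t^{t+1}\|\dot u_i\|^2=o(\delta)$ and $\ell_i=h+o(1)$ on $[t,t+1]$. This contradicts Proposition \ref{quant}, since $\dist(h,\Z)=\epsilon$. The claim is proved.

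Iterating \eqref{barrier} from $t_1$ with $h=k-\epsilon$ gives $\ell_i\geq k-\epsilon-o(1)$ on $[t_1,t_2]$. If $\ell_i\geq k+\epsilon$ at some point of $[t_1,t_2]$, iteration gives $\ell_i(t_2)\geq k+\epsilon-o(1)$, which is false. As $\epsilon$ is arbitrary, $\ell_i=k+o(1)$ uniformly on $[t_1,t_2]$.

By Lemma \ref{vlem}(1), $\int\|\dot u_i\|^2=o(\delta)$ on every unit subinterval of $[t_1,t_2]$. Proposition \ref{quant} applies on each of them with $\alpha\neq0$. So the continuous function $\langle u_i,\psi_{\bar m_i}\rangle$ has no zero on $[t_1,t_2]$, far enough along the sequence. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{s4}

The system is invariant under the involution $(u,v)\mapsto(-u,v)$. This preserves $D,\ell_i,\theta$ and $f$, and reverses $\sg_i$. For a compact metric space $Z$ with a free involution, the \emph{genus} $\gen Z$ is the least $d$ for which there is an odd continuous map $Z\to\R^d\setminus\{0\}$. We use the following standard properties (see \cite[Chapter 7]{Rab}):
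\begin{itemize}
\item The genus is finite, and $\gen Z\leq\gen Y$ if there is an equivariant continuous map $Z\to Y$.
\item The genus of a finite disjoint union of compact invariant sets is the maximum of their genera.
\item The zero set of an odd continuous map $Z\to\R^d$ has genus at least $\gen Z-d$.
\end{itemize}

\subsection{A family of solutions of large genus}

\begin{prop}\label{dirichlet}
There are constants $C_0,C$ with the following property. For every small $\delta>0$ there is a compact set $Z$ of trapped solutions on $(-\infty,0]$, on which the involution acts freely, such that
$$\gen Z\geq2\,\frac{\log\delta}{\log q}-C,$$
and every $U\in Z$ has $D\geq\delta$ and $v(0,\cdot)=(\cos\theta_+,\sin\theta_+)$.
\end{prop}

\begin{proof}
We solve a Dirichlet problem for a sphere of boundary values.

\medskip\noindent\textbf{Boundary values:} Let $v(0,\cdot)$ be the stated constant. If $u_i(0,\cdot)=e^{-\sigma/2}z$ with $z\in C_c^\infty(-\infty,0)$, then
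\begin{equation}\label{test}
D_i(0)\geq\int\Big(\tfrac12(\beta^2z^2-z'^2)-Ce^{2\sigma}z^2-\tfrac34e^{-\sigma}z^4\Big)d\sigma .
\end{equation}
For an integer $h\geq1$ and $1\leq l\leq h$, put $\epsilon_l=l^{-2}+(h+1-l)^{-2}$. Starting at $\sigma=-R$ and moving left, lay down adjacent intervals of lengths $\pi/\beta+\epsilon_l$. Since $\sum\epsilon_l<4$, on the $l$-th interval $e^\sigma$ is comparable to $e^{-R}q^l$. Approximating the first Dirichlet eigenfunction, we find a smooth $z_l$ compactly supported in this interval with
$$|z_l|\leq1,\qquad\int(\beta^2z_l^2-z_l'^2)\,d\sigma\geq C^{-1}\epsilon_l .$$
Since $q^{2l}\leq C\epsilon_l$, we can fix $R$, independently of $h$, so that the second term in \eqref{test} is absorbed by the first. For $g_i=e^{-\sigma/2}\sum_lx_{il}z_l$ we get
$$D_i(0)\geq\sum_l\big(C^{-1}\epsilon_lx_{il}^2-Cq^{-l}x_{il}^4\big).$$

Let $\mathbb S\cong S^{2h-1}$ be the set of $g=(g_1,g_2)$ with $\sum_{i,l}\epsilon_lx_{il}^2=\kappa_0q^h$. Since $q^{h-l}\leq C\epsilon_l^2$, on $\mathbb S$ we have $q^{-l}x_{il}^2\leq C\kappa_0\epsilon_l$. Fix $\kappa_0$ small. Then $|g_i|\leq1$, and any solution with these boundary values has
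\begin{equation}\label{top}
D(0)\geq C^{-1}q^h,\qquad N(0)^2\leq Cq^h .
\end{equation}
We take the largest $h$ for which the first bound gives $D(0)\geq\delta$.

\medskip\noindent\textbf{Solutions:} Consider \eqref{cart} on the unit balls of $\R^3\times\R^5$ and $\R^5\times\R^3$. In the terms without derivatives, replace $u_i$ by its nearest point $\hat u_i$ in $[-1,1]$, and $v$ by its nearest point $\hat v$ in the unit disc. These terms are then bounded by $C(r_1^{-2}+r_2^{-2})$. By Hardy's inequality and $r_i^{-1}\in L^2$, they are bounded in $H^{-1}$ and depend continuously on $U\in L^2$. Inverting the Laplacians with the given boundary values defines a continuous equivariant map
$$\mathcal T:\mathbb S\times L^2\to L^2$$
with relatively compact range. Here $L^2$ consists of functions of the two radii. Let $Z$ be the compact set of pairs $(g,U)$ with $U=\mathcal T(g,U)$.

Testing the equations with $u_i-\hat u_i$ and $v-\hat v$ shows that $u=\hat u$ and $v=\hat v$ on $Z$. So its elements are solutions. Boundary estimates extend \eqref{grad} up to $t=0$, with constants depending on $\mathbb S$. Thus the topology of $Z$ is that of $C^\infty_{loc}$, and $D$ is continuous up to $t=0$. By \eqref{mono}, $D\geq\delta$.

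\medskip\noindent\textbf{Genus:} We show $\gen Z\geq2h$. Let $\varphi:Z\to\R^{2h-1}$ be odd and continuous, and extend it to an odd continuous map on $\mathbb S\times L^2$. For an equivariant orthogonal projection $\Pi$ of finite rank, the map
$$(g,U)\mapsto\big(U-\Pi\mathcal T(g,U),\ \varphi(g,U)\big)$$
is a section of a vector bundle over $(\mathbb S\times\Pi L^2)/\Z_2$. The rank equals the dimension of the base. Deform this section linearly to $(U,\operatorname{pr}g)$, where $\operatorname{pr}$ forgets one of the coordinates $x_{il}$. The zeros stay in a compact set, and the final section has exactly one zero, which is transverse. By invariance of the mod $2$ intersection number, the original section has a zero. Letting $\Pi$ increase to the identity gives a zero of $\varphi$ on $Z$.

\medskip\noindent\textbf{Trapping:} Since $N$ is bounded, it suffices to prove $N(t)^2\leq CD(t)$ when $D(t)$ is less than a small fixed constant. For $t\in[-2,0]$ this follows from \eqref{top} and \eqref{mono}. For $t<-2$ we proceed backwards in unit steps. The estimate at $t+1$ gives $N(t+1)\leq\epsilon_0$. Proposition \ref{coercive} then gives $N(t+1)^2\leq CD(t)$, with the constant of that proposition. Finally $N(t)\leq N(t+1)+\sqrt{D(t)}$ by \eqref{mono}. The constant does not grow from step to step.
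\end{proof}

\subsection{Signed waiting times}

Fix a compact interval $\Theta\subset(0,\pi/2)$ containing $[\theta_-,\theta_+]$ in its interior, and put $\Delta=\theta_+-\theta_-$. Let $p,\kappa,\eta$ be given by Proposition \ref{quiet}. Choose $C_1>1$ so that, at $\eta$-quiet times,
\begin{equation}\label{size}
|\ell_*(t)-k|\leq p+1\quad\Longrightarrow\quad C_1^{-1}q^k\leq D(t)\leq C_1q^k .
\end{equation}
Fix an integer $K>p$ with $C_1q^{K/2}<1$, and put
$$\delta_j=q^{(j+1/2)K}.$$

A \emph{label} is a pair $(i,k)\in\{1,2\}\times\Z$. The label $\lambda_j=(i,jK)$ with $i\equiv j\pmod2$ is called \emph{driving}. All other labels are \emph{passive}. An $\eta$-quiet time $t$ \emph{carries} the label $(i,k)$ if $|\ell_i(t)-k|<\frac12$ and
$$\ell_{i'}(t)>\begin{cases}k+p-\frac12&\text{if $(i,k)$ is driving},\\ k-p-\frac12&\text{if $(i,k)$ is passive}.\end{cases}$$
In this case \eqref{size} and Proposition \ref{quiet}(2) apply.

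\begin{lem}\label{labels}
Every $\eta$-quiet time carries a label. Among the pairs $(U,t)$ with $U$ trapped and $t$ $\eta$-quiet, those carrying a given label $(i,k)$ form an open and closed set. On this set $\sg_i$ is nonzero and locally constant, and for fixed $U$ it does not depend on $t$.
\end{lem}

\begin{proof}
Let $\ell_i\leq\ell_{i'}$, and let $k$ be the integer nearest to $\ell_i$. If $t$ does not carry $(i,k)$, then this label is driving, and $\ell_{i'}$ is within $\frac14$ of an integer $k'\in[k,k+p-1]$. Since $K>p$, the label $(i',k')$ is passive, and $t$ carries it.

The defining inequalities are open conditions. They are also closed, because Proposition \ref{quiet}(2) excludes the half-integer boundary values. The assertions on signs follow from Proposition \ref{quiet}(2) and (4).
\end{proof}

Let $j_0$ be a large even integer, with $\delta_{j_0}\leq\eta/2$. It will be fixed in Lemma \ref{follow}. Let $j_*>j_0$ be even, let $T>3$, and let $Z$ be given by Proposition \ref{dirichlet} with $\delta=\delta_{j_*}$. Constants below are independent of $j_0$, $j_*$ and $T$.

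Choose a continuous function $\zeta\in[0,1]$ of $D(t-2)$ and $D(t+2)$ which equals $1$ at $\eta/2$-quiet times and vanishes at times that are not $\eta$-quiet. For a label $\lambda=(i,k)$ with
\begin{equation}\label{range}
j_0K<k<(j_*+1)K,
\end{equation}
let $Q_\lambda$ be the set of times in $[-T,-3]$ carrying $\lambda$. Define the \emph{clocks}
$$\tau_\lambda=\int_{Q_\lambda}\zeta\sg_i\,dt\quad(\lambda\text{ passive}),\qquad
\tau_j=\int_{Q_{\lambda_j}}\zeta\sg_i\,\max\{(-1)^jf,\kappa D\}\,dt .$$
By Lemma \ref{labels} these are odd continuous functions on $Z$, and there is no cancellation within any of the integrals.

For $U\in Z$ and $j_0<j\leq j_*$ put
$$I_j=\{t\in[-T,0]:\delta_j\leq D(t)<\delta_{j-1}\}.$$
These are consecutive intervals, possibly empty, and they partition the set where $D<\delta_{j_0}$. By \eqref{size}, $Q_{\lambda_j}\subset I_j$. Moreover every label carried by a time in $I_j$ satisfies \eqref{range}.

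\begin{lem}\label{follow}
There is a constant $C_2$ such that the following holds if $j_0$ is large enough. Let $j'\in[j_0,j_*)$ be even. Suppose that all passive clocks of $U\in Z$ vanish, and that $|\tau_j|=|\tau_{j+1}|\leq\Delta$ for all odd $j$ with $j'<j<j_*$. Then for $j'<j\leq j_*$:
\begin{enumerate}
\item[(1).] $I_j$ has length at most $C_2/\delta_j$;
\item[(2).] $\dist(\theta(t),[\theta_-,\theta_+])\leq C_2\sqrt{\delta_j}$ on $I_j$;
\item[(3).] at the right endpoint of $I_j$, $\theta$ is within $C_2\sqrt{\delta_j}$ of $\theta_+$ if $j$ is even, and of $\theta_+-|\tau_j|$ if $j$ is odd.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I_j'$ consist of the points of $I_j$ at distance at least $3$ from its ends. Let $G_j$ be the set of $\eta/2$-quiet times in $I_j'$. Since $D$ is monotone,
$$\int_{I_j'}\log\frac{D(t-2)}{D(t+2)}\,dt\leq4\log\frac{\delta_{j-1}}{\delta_j}=\frac{4\pi K}\beta .$$
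So $I_j\setminus G_j$ has measure at most $C$. The passive clocks vanish, so almost every time in $G_j$ carries a driving label, which must be $\lambda_j$. Hence $\kappa\delta_j|G_j|\leq|\tau_j|\leq\Delta$. This proves (1).

For $t\in I_j$ let $\tau_j(t)\in[0,|\tau_j|]$ be the absolute value of the contribution to $\tau_j$ from times later than $t$. Suppose that $\theta\in\Theta$ on $[t,0]$. By Proposition \ref{quiet}(3), the maximum in the definition of $\tau_j$ then equals $(-1)^jf$ at these times.

Apply Lemma \ref{drift} on $I_j'\cap[t,0]$. By (1) its error is $O(\sqrt{\delta_j})$. The set $I_j'\setminus G_j$ contributes $O(\delta_j)$ both to $\int f$ and to the clock. On $I_j\setminus I_j'$, the angle $\theta$ changes by $O(\sqrt{\delta_j})$ because of \eqref{mono}. The clock changes there by $O(\delta_j)$, because $|f|\leq CD$ at quiet times.

The same estimates hold on the later intervals. Summing them and using $\theta(0)=\theta_+$ gives
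\begin{equation}\label{angle}
\theta(t)=\theta_+-\sum_{l>j}(-1)^l|\tau_l|-(-1)^j\tau_j(t)+O(\sqrt{\delta_j}).
\end{equation}
The main term is $\theta_+-\tau_j(t)$ for even $j$, and $\theta_+-|\tau_j|+\tau_j(t)$ for odd $j$. In both cases it lies in $[\theta_-,\theta_+]$. Fix $j_0$ so large that the error is less than half the distance from $[\theta_-,\theta_+]$ to $\partial\Theta$. Moving backwards from $t=0$, we see by continuity that $\theta$ never leaves $\Theta$ on these intervals. So \eqref{angle} holds on all of them, and this gives (2) and (3).
\end{proof}

\subsection{The oscillating solution}

\begin{defi}
Let $j'\geq j_0$ and $j''\geq j'+4$ be even. A \emph{$(j',j'')$-itinerary} is a trapped solution on a half-line $(-\infty,t_*]$, together with times
$$0=t_{j'+1}<t_{j'+2}<\dots<t_{j''-1}\leq t_*$$
satisfying the following conditions.
\begin{itemize}
\item $D(t_j)=\delta_j$, and $\theta(t_j)$ is within $C_2\sqrt{\delta_j}$ of $\theta_+$ for even $j$ and of $\theta_-$ for odd $j$.
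\item For $j\geq j'+2$, we have $t_j-t_{j-1}\leq C_2/\delta_j$, and $\dist(\theta,[\theta_-,\theta_+])\leq C_2\sqrt{\delta_j}$ on $[t_{j-1},t_j]$.
\end{itemize}
\end{defi}

\begin{prop}\label{itinerary}
For some even $j'\geq j_0$ there are $(j',j'')$-itineraries for all even $j''\geq j'+4$.
\end{prop}

\begin{proof}
Let $Y$ be the compact set of all solutions on $(-\infty,1)$ with $D(0)\geq\delta_{j_0}$. The involution acts freely on $Y$. Indeed, if $u\equiv0$ then $D\leq\frac12\|\dot v\|^2=-\dot D/12$. So $D$ would be unbounded as $t\to-\infty$, contrary to \eqref{grad}. Hence $\gen Y<\infty$.

Suppose the proposition is false. Then for any $b$ we can successively choose even integers $j_0<j_1<\dots<j_b$, with gaps at least $4$, such that no $(j_{l-1},j_l)$-itinerary exists for any $l$. Form the clocks with
$$j_*=j_b,\qquad T>3+\sum_{j_0<j\leq j_*}C_2/\delta_j .$$
Let $Z'\subset Z$ be the set where all passive clocks vanish and where, for each $l$, the clocks $\tau_j$ with $j_{l-1}<j\leq j_l$ have a common value $\hat\tau_l$.

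There are at most $2(j_*+1)K$ labels satisfying \eqref{range}. In each of the $b$ blocks we impose one equation fewer than the number of driving labels. So $Z'$ is defined by at most $2(j_*+1)K-b$ odd equations. Proposition \ref{dirichlet} gives $\gen Z\geq(2j_*+1)K-C$, and therefore
\begin{equation}\label{large}
\gen Z'\geq b-K-C .
\end{equation}

Suppose some $U\in Z'$ has $|\hat\tau_l|=\Delta$, and $|\hat\tau_{l'}|<\Delta$ for all $l'>l$. Then the intervals $I_j$ with $j_{l-1}<j\leq j_l$ are nonempty. Let $t_j$ be the common endpoint of $I_j$ and $I_{j+1}$. By Lemma \ref{follow}, a translate of $U$ is a $(j_{l-1},j_l)$-itinerary, which we have excluded.

It follows that $Z'$ is the disjoint union of the relatively open invariant sets
\begin{align*}
Z_0&=\{|\hat\tau_l|<\Delta\text{ for all }l\},\\
Z_l&=\{|\hat\tau_l|>\Delta,\ |\hat\tau_{l'}|<\Delta\text{ for all }l'>l\},\qquad1\leq l\leq b .
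\end{align*}
Each of them is therefore compact. For $l\geq1$ the odd function $\hat\tau_l$ does not vanish on $Z_l$, so $\gen Z_l\leq1$.

For $U\in Z_0$, Lemma \ref{follow}(1) and the choice of $T$ show that the $I_j$ do not cover $[-T,0]$. Thus $D(-T)\geq\delta_{j_0}$, and $U\mapsto U(\cdot-T)$ maps $Z_0$ equivariantly into $Y$. We conclude that
$$\gen Z'\leq\max\{1,\gen Y\}.$$
Since $Y$ does not depend on $b$, this contradicts \eqref{large} for large $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the itineraries of Proposition \ref{itinerary} and let $j''\to\infty$. For each fixed $j$ the times $t_j$ are bounded. For large $j$, the inequality $|\dot\theta|\leq C\|\dot v\|$ and \eqref{mono} give
$$\Delta/2\leq C\sqrt{(t_j-t_{j-1})\delta_{j-1}} .$$
So the domains exhaust $\R$. By \eqref{grad} and a diagonal argument, we obtain a solution $U$ on $\R$ with $N^2\leq C_0D$, and times $t_j\to\infty$ satisfying the conditions of an itinerary for all $j>j'$. In particular $D(t)\to0$ and $N(t)\to0$ as $t\to\infty$. Since $\theta$ is continuous, its set of limit points is exactly $[\theta_-,\theta_+]$.

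Let $A=A_U$. By Proposition \ref{stationary}, $A$ and the $A_\theta$ are stationary admissible Yang-Mills connections, and $A$ satisfies the curvature bound in (I). This gives $\int_{B_R}|F_A|^2\leq CR^6$.

Dilation by $R$ corresponds to translation of $t$ by $\log R$. For any sequence $R\to\infty$, a subsequence of the translates of $U$ converges in $C^\infty_{loc}$. The limit has $D\equiv0$ and $N\equiv0$. By \eqref{mono} it equals $U_\theta$, where $\theta=\lim\theta(\log R)$. Hence the tangent cones at infinity are exactly the $A_\theta$ with $\theta\in[\theta_-,\theta_+]$. The curvatures converge in $L^2_{loc}(\R^{10})$ by (I) and dominated convergence. The cones are pairwise inequivalent by Lemma \ref{distinct}.
\end{proof}

\end{document}
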